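\documentclass[12pt]{amsart}
\usepackage[textwidth=420pt,marginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand\O{\mathcal O}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\bA{\mathbb A}
\newcommand\TT{\mathbb T}
\newcommand\LL{\mathbb L}
\newcommand\fM{\mathfrak M}
\newcommand\fC{\mathfrak C}
\newcommand\sI{\mathscr I}
\newcommand\sP{\mathscr P}
\newcommand\cX{\mathcal X}
\newcommand\cZ{\mathcal Z}
\newcommand\cJ{\mathcal J}
\newcommand\cT{\mathcal T}
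\newcommand\sfR{\mathsf R}
\newcommand\sfH{\mathsf H}
\newcommand\sfE{\mathsf E}
\newcommand\sfDT{\mathsf{DT}}
\newcommand\sfPT{\mathsf{PT}}
\newcommand\DT{\mathrm{DT}}
\newcommand\PT{\mathrm{PT}}
\newcommand\vir{\mathrm{vir}}
\newcommand\red{\mathrm{red}}
\newcommand\hA{\widehat A}
\newcommand\wt{\widetilde}
\newcommand\sHom{\mathcal{H}\mathit{om}}
\newcommand\Nek[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Gr}{Gr}
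\DeclareMathOperator{\GL}{GL}

\begin{document}
\title[$\DT$--$\PT_0$ correspondence for cycles]{The $\DT$--$\PT_0$ correspondence on Calabi-Yau 4-folds modulo rational equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bae, Kool and Park conjectured that the Nekrasov genera of Hilbert schemes of surfaces and of moduli spaces of $\PT_0$ pairs on a Calabi-Yau 4-fold differ by the contribution of points. We prove that this relation holds before integration, as an identity of equivariant cycles modulo rational equivalence on a common contraction of the two moduli spaces. We also compute the contribution of points in closed form, as a cycle on the symmetric products. Both results hold for every quasi-projective Calabi-Yau 4-fold, with no assumption on properness, fixed loci or orientability. In the projective case the correspondence also holds for reduced virtual cycles. Conversely, the Nekrasov genus and its degenerations are the only multiplicative insertions for which the identity of cycles holds.
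\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $X$ be a Calabi-Yau 4-fold, by which we mean a smooth connected quasi-projective complex variety of dimension 4 with a volume form. Let $T$ be an algebraic torus, possibly trivial, which acts on $X$ and preserves the volume form, and let $L$ be a $T$-equivariant line bundle. Fix $\gamma\in H^4_c(X,\Q)$ and $\beta\in H^6_c(X,\Q)$, and put
\[v_n=(0,0,\gamma,\beta,n-\gamma\cdot\td_2(X)).\]
Bae, Kool and Park \cite{BKP1} count surfaces on $X$ by means of pairs $(F,s)$, where $F$ is a coherent sheaf with proper support, $\ch(F)=v_n$, and $s\in H^0(F)$. The pairs with $s$ surjective form the Hilbert scheme $\sI_n$. A pair is $\PT_0$ \emph{stable} if $\coker(s)$ is 0-dimensional and $F$ has no non-zero 0-dimensional subsheaf. These pairs form a quasi-projective scheme $\sP_n$.

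Given an orientation, each of these spaces has a virtual cycle of dimension $n-\frac12\gamma^2$ and a twisted virtual structure sheaf \cite{OT}. Write $L_F=R\pi_*(F\otimes L)$ for the tautological complex. The \emph{Nekrasov genus} of $\sI_n$ is
\[\Nek{L}^{\DT}_{\gamma,\beta,n}=\chi\big(\sI_n,\widehat\O^{\vir}\otimes\widehat\Lambda^\bullet(L_F\otimes y^{-1})\big),\qquad \widehat\Lambda^\bullet V=\Lambda_{-1}V\otimes(\det V)^{-\frac12}.\]
It is defined by localization when the $T$-fixed locus is proper. The same formula on $\sP_n$ defines $\Nek{L}^{\PT_0}_{\gamma,\beta,n}$.

\begin{conjecture}[{\cite[Conj.~1.3, 3.14, Rem.~3.11]{BKP2}}]\label{conj}
Suppose that $X$ is projective and $T$ is trivial, or that the $T$-fixed loci of the moduli spaces consist of isolated reduced points. Then, for a suitable choice of signs,
\[\frac{\sum_n\Nek{L}^{\DT}_{\gamma,\beta,n}\,q^n}{\sum_n\Nek{L}^{\DT}_{0,0,n}\,q^n}=\sum_n\Nek{L}^{\PT_0}_{\gamma,\beta,n}\,q^n.\]
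In the projective case the same holds for the reduced theory of \cite{BKP1}.
\end{conjecture}

This is a statement about numbers. It needs properness, and its global form needs orientations. The second requirement is not a formality. Orientability is known for projective $X$ under a topological condition on $H^3(X,\Z)$ \cite[\S13]{JU}, and Karpov \cite{Kar} has found a non-orientable moduli space on a non-compact Calabi-Yau 4-fold. In this paper we prove an explicit identity of algebraic cycles which needs neither assumption.

\subsection{The correspondence for cycles}

Cycles on $\sI_n$ and $\sP_n$ can be compared only after mapping both spaces to a third one.

\begin{definition}\label{def:stack}
Let $\fM_n$ be the stack of pairs $(F,s)$ with proper support and $\ch(F)=v_n$, such that $\coker(s)$ has finite support.
\end{definition}

We show that $\fM_n$ has a separated good moduli space $M_n$. Its points are the pairs $(Z,\zeta)$, where $Z\subset X$ is a proper subscheme of class $(\gamma,\beta)$ without embedded or isolated points, and $\zeta$ is an effective 0-cycle of degree $n-\chi(\O_Z)$. The natural maps
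\[\sI_n\xrightarrow{\ \rho\ }M_n\xleftarrow{\ \rho\ }\sP_n\]
are proper. They retain the whole scheme structure away from finitely many points. For $\gamma=\beta=0$ the first one is the Hilbert-Chow morphism $\Hilb^n(X)\to\Sym^nX$.

The orientation double covers of $\sI_n$ and $\sP_n$ are pulled back from one \'etale double cover $\wt M_n\to M_n$. We mark base change along this cover by a tilde, so that $\wt\sI_n$ and $\wt\sP_n$ have canonical virtual cycles. The Hilbert schemes of points are oriented once and for all in Section \ref{sec:or}. Addition of 0-cycles lifts to finite maps
\[\sigma:\wt M_n\times\Sym^kX\to\wt M_{n+k}.\]
For a $T$-space $Y$ put $\hA(Y)=\prod_dA^T_d(Y)\otimes\Q(y^{\frac12})$. Push-forward along addition of cycles makes $\bigoplus_k\hA(\Sym^kX)$ a commutative ring and $\bigoplus_n\hA(\wt M_n)$ a module over it. We write $\star$ for both products. Define
\begin{equation}\label{eq:class}
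\sfDT_n=\rho_*\Big(\sqrt{\td}(T^{\vir})\,\ch\big(\widehat\Lambda^\bullet(L_F\otimes y^{-1})\big)\cap[\wt\sI_n]^{\vir}\Big)\in\hA(\wt M_n).
\end{equation}
Define $\sfPT_n\in\hA(\wt M_n)$ and $\sfH_k\in\hA(\Sym^kX)$ by the same formula on $\wt\sP_n$ and on $\Hilb^k(X)$. By the Riemann-Roch theorem of \cite{OT}, these are the cycles whose integrals are the Nekrasov genera.

Let $\Delta_k:X\to\Sym^kX$ be the map $x\mapsto kx$, and let $\psi_r$ act on $A^T_d(X)$ as multiplication by $r^{-d}$. Put
\[\kappa_X=\ch(\Omega_X-T_X)\td(X)\cap[X],\qquad [y^kL^{-k}]=y^{\frac k2}e^{-\frac k2c_1(L)}-y^{-\frac k2}e^{\frac k2c_1(L)},\]
where $T_X$ is the tangent bundle.

\begin{theorem}\label{thm:main}
For all $X,T,L,\gamma,\beta$ we have
\begin{align}
\sum_n\sfDT_n\,q^n&=\Big(\sum_n\sfPT_n\,q^n\Big)\star\Big(\sum_{k\geq0}\sfH_k\,q^k\Big),\label{eq:fact}\\
\sum_{k\geq0}\sfH_k\,q^k&=\exp_\star\Bigg(\sum_{k\geq1}q^k\,\Delta_{k*}\Big([y^kL^{-k}]\cap\sum_{r\mid k}\frac1r\,\psi_r(\kappa_X)\Big)\Bigg).\label{eq:points}
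\end{align}
If $X$ is projective and $T$ is trivial, then \eqref{eq:fact} also holds when $\sfDT_n$ and $\sfPT_n$ are formed with the reduced virtual cycles.
\end{theorem}

For trivial $T$ we have $\kappa_X=-c_3(X)$, and the inner sum in \eqref{eq:points} is $-c_3(X)\sum_{r\mid k}r^{-2}$. The part of top dimension of the theorem involves no insertion at all.

\begin{corollary}\label{cor:cycles}
In the equivariant Chow group of $\wt M_n$ we have
\[\rho_*[\wt\sI_n]^{\vir}=\sum_{k\geq0}\frac{(-1)^k}{k!}\,\rho_*[\wt\sP_{n-k}]^{\vir}\star c_3(X)^{\star k}.\]
\end{corollary}

At the other extreme, one can integrate.

\begin{corollary}\label{cor:num}
Suppose that $X^T$ and all $\sI_n^T$ are proper, and that all $\sI_n$ are orientable. Then there are orientations, independent of $L$, such that
\[\sum_n\Nek{L}^{\DT}_{\gamma,\beta,n}\,q^n=\Exp\Big(\sum_{j\geq1}\chi\big(X,(\Omega_X-T_X)\otimes[y^jL^{-j}]\big)q^j\Big)\cdot\sum_n\Nek{L}^{\PT_0}_{\gamma,\beta,n}\,q^n.\]
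Here $\Exp$ is the plethystic exponential, and the first factor on the right is the $\DT$ series for $\gamma=\beta=0$. If $X$ is projective and $T$ is trivial, this factor is
\[\big(M(y^{\frac12}q)\,M(y^{-\frac12}q)\big)^{\frac12\int_Xc_1(L)c_3(X)},\qquad M(q)=\prod_{j\geq1}(1-q^j)^{-j},\]
and the formula holds for the reduced invariants as well.
\end{corollary}

The hypotheses say only that the $\DT$ series in Conjecture \ref{conj} are defined by global orientations. Under them the conjecture follows, with no condition on the dimension or the scheme structure of the fixed loci.

\subsection{Uniqueness of the insertion}

It is stressed in \cite{BKP2} that the Nekrasov insertion should be the right one for surfaces, although $\rk L_F$ differs from the virtual dimension. At the level of cycles it is essentially the only possible one.

Let $\Bbbk$ be a field of characteristic zero, and let $f,g\in\Bbbk[\![x]\!]$ with $f$ odd, $f'(0)=1$ and $g(0)\neq0$. In \eqref{eq:class}, replace the two characteristic classes by
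\begin{equation}\label{eq:fg}
\prod_x\Big(\frac{x}{f(x)}\Big)^{\frac12}\cdot\prod_vg(v),
\end{equation}
where $x$ and $v$ run over the virtual Chern roots of $T^{\vir}$ and $L_F$. Since $T^{\vir}$ is self-dual, every multiplicative class of it with constant term 1 has this form. The Nekrasov genus is the case $f=e^{x/2}-e^{-x/2}$, $g=y^{1/2}e^{-x/2}-y^{-1/2}e^{x/2}$.

\begin{theorem}\label{thm:unique}
The identity \eqref{eq:fact} with insertion \eqref{eq:fg} holds for all $X,T,L,\gamma,\beta$ if and only if $f''=\lambda f$ and $g''=\lambda g$ for some $\lambda\in\Bbbk$.
\end{theorem}

These pairs $(f,g)$ are the Nekrasov genus, its rescalings, and their limits.

\subsection{Relations to earlier work}

The case $\gamma=0$ of the conjecture goes back to Cao, Kool and Monavari \cite{CKM}. Special cases were reduced to 3-folds by Lefschetz principles in \cite{Par} for curves and in \cite{BKP2} for surfaces. Bojko, Kuhn, Liu and Thimm \cite{BKLT} recently proved a general wall-crossing formula for Calabi-Yau 4 categories, with values in localized homology or $K$-homology and under an orientability assumption. They name the conjectures of \cite{BKP2} among its future applications. We do not use their formula.

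The integral of \eqref{eq:points} for $X=\C^4$ is Nekrasov's Magnificent Four formula \cite{Nek}, proved by Kool and Rennemo \cite{KR}. It is an input here. The integral for projective $X$ is due to Bojko \cite{Boj}, conditionally on wall-crossing statements since proved in \cite{BKLT}. Numerical formulae for local geometries are in \cite{Loc}. The 3-fold model for \eqref{eq:points} is Okounkov's proof of Nekrasov's formula \cite{Oko}. As identities of cycles, \eqref{eq:fact} and \eqref{eq:points} appear to be new, also for curves and for points.

Our proof of \eqref{eq:fact} adds to a pair $(F,s)$ a subspace of $H^0(F(m))$. The stability condition is a Grassmannian version of the one used by Mochizuki \cite{Moc}, Nakajima-Yoshioka \cite{NY} and Kuhn-Liu-Thimm \cite{KLT}. The use of Jouanolou devices to obtain virtual cycles on such spaces comes from \cite{KLT,BKLT}. See also \cite[App.~A]{BKP1} for virtual cycles on quotient stacks. We weight the Grassmannian directions by the Todd class. A rigidity argument in the style of \cite{Oko} then makes the wall-crossing terms telescope, and the result has the shape of Bridgeland's Hall algebra identity \cite{Bri}. The computation uses only that $[\O_X\to F]$ has rank one and trivial determinant, which explains why $\rk L_F$ is irrelevant.

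To prove \eqref{eq:points}, we realize a neighbourhood of any configuration of points of $X$ inside a universal family of zero loci. The Chow groups of the fibre powers of this family are controlled by a stratification argument, familiar from work on the Franchetta property \cite{FLV}.

\subsection{Open questions}

We work with rational coefficients and do not know whether Theorem \ref{thm:main} lifts to integral $K$-theory or to derived categories. We do not decide when $\sI_n$ is orientable. The comparison of $\PT_0$ with $\PT_1$ pairs is not addressed.

\subsection{Notation and conventions}
\begin{itemize}
\item Spaces are separated algebraic spaces of finite type over $\C$. Chow groups are the equivariant groups of \cite{EG}, with rational coefficients.
\item Identities in $\hA$ are checked on the mixed spaces over the approximations of $BT$ by products of projective spaces. There, Chern classes of positive degree are nilpotent. We suppress this from the notation.
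\item We fix a smooth projective $T$-equivariant compactification $\overline X$ of $X$, with an equivariant very ample line bundle $\O(1)$. Projection along $X$ or $\overline X$ is denoted by $\pi$. The maximal 0-dimensional subsheaf of $F$ is $T_0(F)$.
\item For a class $V$ with virtual Chern roots $v$, we put $[V]=\prod(e^{v/2}-e^{-v/2})$ whenever this makes sense. Thus $\ch\widehat\Lambda^\bullet(V\otimes y^{-1})=[yV^\vee]$.
\item As in \cite{OT}, the virtual cycle of a symmetric complex of odd rank is zero. The identity \eqref{eq:fact} is then trivial, so we assume that the rank is even.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

We need virtual cycles on spaces which are smooth over $\fM_n$. The construction is modelled on \cite{BKLT}. We give it in a form which covers non-compact $X$ and reduced cycles directly. Everything in this section is equivariant for a torus. On an affine scheme, equivariant vector bundles are projective objects. So perfect complexes and their morphisms are bounded complexes of vector bundles and chain maps up to homotopy.

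\subsection{Symmetric complexes}

For a complex $E$ put $E^\dagger=E^\vee[-2]$. A \emph{symmetric complex} is a perfect complex $\TT$ with a self-adjoint isomorphism $\TT\cong\TT^\dagger$ in the derived category. The signs are such that the pairing in degree 1 is symmetric. A \emph{self-dual representative} of $\TT$ is a bounded complex of vector bundles $E_\bullet$, with $E_i$ in degree $i$, which represents $\TT$ and on which the form is a self-adjoint isomorphism of complexes. Then $E_1$ is an orthogonal bundle, and the cocycles in $E_1$ are orthogonal to $dE_0$.

\begin{lemma}\label{lem:rep}
On an affine scheme, every symmetric complex has a self-dual representative. Any two become isometric, compatibly with their identifications with $\TT$, after adding acyclic self-dual complexes.
\end{lemma}
\begin{proof}
Represent the form by a quasi-isomorphism $\psi:P\to P^\dagger$, made self-adjoint by averaging. Choose an acyclic complex $D$ in degrees $\leq1$ and a chain map $b:D\to P^\dagger$ which is surjective in degrees $\leq0$. Replace $P$ by $P\oplus D$, with the form $\left(\begin{smallmatrix}\psi&b\\b^\dagger&0\end{smallmatrix}\right)$. Now $\psi$ is surjective in degrees $\leq0$, hence split injective in degrees $\geq2$. So $\ker\psi$ lies in degrees $\leq1$ and $\coker\psi$ in degrees $\geq1$. As $\coker\psi\cong(\ker\psi)[2]$ in the derived category, both are acyclic. The terms of $\coker\psi$ in degrees $\geq2$ are locally free, hence so is the term in degree 1. Therefore $P/\ker\psi$ is a self-dual representative.

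Let $g:E\to E'$ be a homotopy equivalence of two representatives which induces the identity of $\TT$. Use the forms to identify $E^\dagger=E$ and $E'^\dagger=E'$. The self-adjoint map $g^\dagger g-1$ is null-homotopic, so it factors as $ba$ through an acyclic complex $D$. Then
\[(g,\,a,\,-\tfrac12b^\dagger):E\to E'\oplus(D\oplus D^\dagger)\]
is an isometric embedding of complexes. Its orthogonal complement is acyclic and self-dual.
\end{proof}

For an isotropic subspace $\Lambda$ of a quadratic space $E$, orientations of $E$ and of $\Lambda^\perp/\Lambda$ correspond. The rule is that preimages of positive maximal isotropic subspaces are positive. An \emph{orientation of $\TT$ at a point $x$} is an orientation of the quadratic space $h^1(\TT|_x)$. In a self-dual representative this space is $\Lambda^\perp/\Lambda$ with $\Lambda=d(E_0|_x)$, so we obtain an orientation of $E_1|_x$. Thus the orientations at all points form an \'etale double cover, which is independent of $E_\bullet$ by Lemma \ref{lem:rep}. An \emph{orientation} of $\TT$ is a section of this cover. For 3-term complexes this is the notion of \cite{OT}.

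For a complex $K$ put $\Hyp(K)=K\oplus K^\dagger$. We give it the \emph{standard orientation}, for which $K_1\subset K_1\oplus K_1^\vee$ has sign
\begin{equation}\label{eq:sign}
(-1)^{\sum_{i\geq2}\rk K_i}.
\end{equation}
Equivalently, $h^1(K|_x)$ has sign $(-1)^{\sum_{i\geq2}\dim h^i(K|_x)}$ at every point $x$. So this orientation does not depend on the representative of $K$, and it is compatible with direct sums.

\subsection{Virtual cycles}

Let $E$ be an oriented orthogonal bundle of even rank on $U$, and let $C\subset E$ be a closed subcone with $C_\red$ isotropic. Oh and Thomas \cite[\S3]{OT} define a map $\sqrt{0_E^!}:A_*(C)\to A_*(U)$. It is the localized square root Euler class $\sqrt e(E,s)$ of the tautological section $s$ on $C_\red$. This class is bivariant. For an isotropic subbundle $\Lambda$ orthogonal to $s$, it satisfies the reduction formula
\begin{equation}\label{eq:redform}
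\sqrt e(E,s)=e(\Lambda,s_2)\circ\sqrt e(\Lambda^\perp/\Lambda,s_1),
\end{equation}
where $s_1$ is the induced section and $s_2$ is the section of $\Lambda$ on the zero locus of $s_1$ \cite[Lem.~4.5]{KP}. It is also multiplicative for external orthogonal sums. Indeed, after blowing up we may assume that each of the two sections lies in an isotropic subbundle of rank $\leq1$. Then \eqref{eq:redform} reduces the claim to the multiplicativity of $\sqrt e(E)$.

\begin{definition}
Let $\sfR$ be a vector bundle on a space $Y$. A \emph{symmetric obstruction theory with excess $\sfR$} is a symmetric complex $\TT$ with a morphism $\phi:\TT^\vee\to\tau^{\geq-1}\LL_Y$ such that $\tau^{\geq-1}\cone(\phi)\cong\sfR^\vee$.
\end{definition}

For $\sfR=0$ this is an obstruction theory in the usual sense. Such theories pull back along smooth morphisms, and the excess is then extended by the relative tangent bundle.

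Suppose first that $Y=U$ is affine. Embed it in a linear representation $\bA$, with ideal $J$, and write $\partial:J/J^2\to\Omega_\bA|_U$ for the de Rham differential. Choose a self-dual representative $E_\bullet$. Then $\phi$ is given by
\begin{equation}\label{eq:chain}
\tau\in\Gamma(E_1\otimes J/J^2),\quad\theta\in\Gamma(E_0\otimes\Omega_\bA|_U),\qquad d\tau=0,\quad\partial\tau=\pm d\theta.
\end{equation}
Let $C=C(E_\bullet)$ be the scheme-theoretic image of
\[\tau+d:C_{U/\bA}\times_UE_0\to E_1.\]

We need a second description of $C$. The cone of $\phi$ ends in
\[E_1^\vee\to E_0^\vee\oplus J/J^2\to E_{-1}^\vee\oplus\Omega_\bA|_U\to E_{-2}^\vee\to\cdots.\]
After the first term, its only cohomology is $\sfR^\vee$ at the third term. Lift $\sfR^\vee$ to the cocycles and add it to the second term, so that the sequence becomes exact. Let $B^\vee$ be the kernel of $E_0^\vee\oplus\sfR^\vee\to E_{-1}^\vee$. We obtain exact sequences
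\[0\to B^\vee\to E_0^\vee\oplus\sfR^\vee\to E_{-1}^\vee\to\cdots,\qquad E_1^\vee\to B^\vee\oplus J/J^2\to\Omega_\bA|_U\to0.\]
By the first, $B$ is a quotient bundle of $E_0\oplus\sfR$, with $K$-theory class
\begin{equation}\label{eq:B}
B=\sfR+\sum_{i\leq0}(-1)^iE_i.
\end{equation}
The map $B\to E_1$ is induced by $(d,0)$. The second sequence says that $[E_1^\vee\to B^\vee]$ is a perfect obstruction theory. By \cite{BF}, $C$ is therefore a closed subcone of $E_1$, and
\begin{equation}\label{eq:torsor}
p:C_{U/\bA}\times_UB\to C\quad\text{is a torsor under }T_\bA.
\end{equation}

Since we work with Chow groups, no isotropy hypothesis is needed. The next argument is a variant of the cone reduction of Kiem and Li \cite{KL}.

\begin{lemma}\label{lem:iso}
The quadratic form of $E_1$ vanishes on $C_\red$. So does the linear form $(-,e)$, for every section $e$ of $E_1$ with $de=0$.
\end{lemma}
\begin{proof}
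Cocycles are orthogonal to $dE_0$. So it suffices to show that $(\tau,\tau)\in J^2/J^3$ and $(\tau,e)\in J/J^2$ vanish at the closed points of $C_{U/\bA}$. By \eqref{eq:chain}, both are killed by $\partial$. They therefore lift to functions $f\in J^j$ with $\partial f\in J^j\Omega_\bA$, where $j=2$ and $j=1$ respectively.

Let $a:\Spec\C[\![t]\!]\to\bA$ be an arc along which $J$ generates $(t^r)$, with $r\geq1$. Then $a^*f$ vanishes at $t=0$ and its derivative is divisible by $t^{jr}$. Hence $a^*f\in(t^{jr+1})$, so the class of $f$ in $J^j/J^{j+1}$ vanishes on the line in $C_{U/\bA}$ determined by the arc. Every line arises in this way, because each point of the exceptional divisor of $\mathrm{Bl}_U\bA$ is the centre of an arc not contained in that divisor.
\end{proof}

Given an orientation, we define $[U]^{\vir}=\sqrt{0^!_{E_1}}\,[C]$. It has dimension $\frac12\rk\TT+\rk\sfR$.

\begin{proposition}\label{prop:vir}
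The class $[U]^{\vir}$ is independent of the choices made. It commutes with smooth pull-back and with external products.
\end{proposition}
\begin{proof}
A homotopy changes $\tau$ by a map which factors through $E_0$, so it does not change $C$. For a smooth morphism $U'\to U$, embed $U'$ in some $\bA'=\bA\times\bA''$ over $\bA$. Then $C_{U'/\bA'}\to C_{U/\bA}\times_UU'$ is smooth and surjective \cite[\S3]{BF}, so $C$ commutes with pull-back. For $U'=U$ this shows independence of the embedding. The normal cone of a product is the product of the normal cones, which gives the last claim.

Finally, let $H$ be acyclic and self-dual. Then $\Lambda=dH_0$ is a positive maximal isotropic subbundle of $H_1$, and $C(E\oplus H)=C(E)\times_U\Lambda$. By \eqref{eq:redform} the class does not change. Now apply Lemma \ref{lem:rep}.
\end{proof}

A \emph{Jouanolou device} for $Y$ is a torsor $a:U\to Y$ under a vector bundle, with $U$ an affine scheme. It induces an isomorphism on Chow groups. If one exists, we define $[Y]^{\vir}$ by $a^*[Y]^{\vir}=[U]^{\vir}$. Two devices are compared through their fibre product, so $[Y]^{\vir}$ is well defined. For a 3-term theory without excess on a quasi-projective scheme it is the class of \cite{OT}, as one sees by pulling back the self-dual resolution used there.

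\subsection{Virtual localization}

Suppose that the torus is $T\times\C^*$. Let $z=e^u$ be the weight one character of $\C^*$. Superscripts $f$ and $m$ denote fixed and moving parts for $\C^*$. Let $Y$ have an oriented theory with excess $\sfR$, and a Jouanolou device. On the fixed locus $i:Y^f\hookrightarrow Y$ we have
\[\TT|_{Y^f}=\TT^f\oplus\Hyp(K),\]
where $K$ is the part of positive weight. We orient $\TT^f$ so that this decomposition preserves orientations. The conormal sheaf of $Y^f$ has no part of weight zero, so the weight zero part of $\LL_{Y^f/Y}$ lies in degrees $\leq-2$. It follows that $\phi$ makes $\TT^f$ a theory on $Y^f$ with excess $\sfR^f$.

The following is a version of the localization formulae of \cite{OT,BKLT}. The proof follows \cite{GP}.

\begin{proposition}\label{prop:loc}
After inverting $u$, we have
\[[Y]^{\vir}=i_*\frac{[Y^f]^{\vir}}{e(K)\,e(\sfR^m)}.\]
\end{proposition}
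\begin{proof}
We omit push-forwards along closed embeddings. Let $p:Z'\to Z$ be a torsor under a vector bundle $P$, and let $Z_0\subset Z$ be closed and pointwise fixed. The fixed locus of $p^{-1}(Z_0)$ is a $P^f$-torsor $p_0:Z_0'\to Z_0$, and $p^{-1}(Z_0)=Z_0'\times_{Z_0}P^m$. Hence
\begin{equation}\label{eq:help}
p^*\alpha=p_0^*\big(\alpha/e(P^m)\big)\qquad\text{for }\alpha\in A_*(Z_0).
\end{equation}
Applied to a Jouanolou device, this reduces us to the case where $Y=U$ is affine.

The cone $C'$ of $U^f$ is computed from $\bA^f$, $E^f_\bullet$ and $B^f$. Specializing the equality $[\bA^f]=e(T_\bA^m)\cap[\bA]$ to the normal cone of $U$ gives $[C_{U/\bA}]=[C_{U^f/\bA^f}]/e(T^m_\bA)$. By \eqref{eq:torsor} and \eqref{eq:help},
\[p^*[C]=[C_{U/\bA}\times B]=\frac{[C_{U^f/\bA^f}\times B^f]}{e(T_\bA^m)\,e(B^m)}=p^*\frac{[C']}{e(B^m)}.\]
Since $p^*$ is injective, $[C]=[C']/e(B^m)$. Let $\epsilon$ be the sign \eqref{eq:sign}. Formula \eqref{eq:redform} with $\Lambda=K_1$ gives $\sqrt{0^!_{E_1}}[C']=\epsilon\,e(K_1)\cap[U^f]^{\vir}$. On the other hand $E_i^m=K_i\oplus K_{2-i}^\vee$, so \eqref{eq:B} gives
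\[e(B^m)=\epsilon\,e(\sfR^m)\prod_{i\neq1}e(K_i)^{(-1)^i}.\]
Dividing, we obtain the formula.
\end{proof}

\begin{remark}\label{rem:red}
Suppose that $\TT=\TT^{\red}\oplus(\Xi\otimes\O)[-1]$ orthogonally, where $\Xi$ is an oriented quadratic vector space with trivial torus action. We now ask that $\TT^\red$, rather than $\TT$, have even rank. Use only representatives of the form $E^{\red}_\bullet\oplus\Xi[-1]$. By Lemma \ref{lem:iso} we have $C_\red\subset E_1^\red$, so we may define $[Y]^\red$ by applying $\sqrt{0^!_{E_1^\red}}$ to $[C]$. Propositions \ref{prop:vir} and \ref{prop:loc} hold for this class, with the same proofs. If the restriction of $\phi$ to $(\TT^\red)^\vee$ is an obstruction theory, then its cone is the isomorphic image of $C$ in $E_1^\red$ and defines the same cycle. So $[Y]^\red$ agrees with the reduced virtual cycle of \cite{BKP1}.
\end{remark}

\section{Moduli spaces and virtual structures}

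\subsection{The good moduli space}

A \emph{filtration} of a pair $(F,s)$ in $\fM_n$ is a finite descending filtration $(F^i)_{i\in\Z}$ of $F$ such that $s\in F^0$ and $F^1$ has finite support. Then $\gr^iF$ has finite support for all $i\neq0$. By the Rees construction, filtered pairs are the morphisms $[\bA^1/\C^*]\to\fM_n$. The origin maps to $(\gr F,s)$, with $s$ in degree 0.

To a pair $(F,s)$ we attach the subscheme $Z$ and the 0-cycle $\zeta$ given by
\[\O_Z=\im\big(\O_X\to F/T_0(F)\big),\qquad\zeta=[T_0(F)]+\big[(F/T_0(F))/\O_Z\big].\]
Let $\fC_k$ be the stack of 0-dimensional sheaves of length $k$ on $X$. Its good moduli space is $\Sym^kX$.

\begin{proposition}\label{prop:gms}
The stack $\fM_n$ has a separated good moduli space $M_n$. Two pairs have the same image in $M_n$ if and only if they have the same $(Z,\zeta)$. The direct sum $\fM_n\times\fC_k\to\fM_{n+k}$ induces a finite morphism $M_n\times\Sym^kX\to M_{n+k}$.
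\end{proposition}
\begin{proof}
It suffices to treat $\overline X$, and to show that $M_n$ is proper in this case. Indeed, by the description of the points, the pairs supported in $X$ then form a saturated open substack, and fixing the Chern character in $H^*_c(X,\Q)$ selects some of its connected components. So let $X$ be projective. The Calabi-Yau condition plays no role.

The Hilbert scheme $\sI_n$ is empty for $n\ll0$ \cite[Prop.~2.14]{BKP1}. Hence $\coker(s)$ has bounded length on $\fM_n$, the stack $\fM_n$ is of finite type, and it is empty for $n\ll0$. It is open in the stack of all pairs. The latter is affine over the stack of coherent sheaves, so it has affine diagonal and is $\Theta$-reductive and $\mathsf S$-complete \cite[\S3, \S7]{AHH}. By \cite[Thm.~A]{AHH}, a proper good moduli space exists if $\fM_n$ inherits these two properties and satisfies the existence part of the valuative criterion. Let $R$ be a discrete valuation ring with uniformizer $t$.

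Let $S$ be $\Spec R[a]$ or $\Spec R[a,b]/(ab-t)$, with its usual $\C^*$-action and closed fixed point $0$. An equivariant family in $\fM_n$ over $S\setminus0$ extends by push-forward to a flat family of pairs over $S$. We must check that the fibre over $0$ lies in $\fM_n$. The family over $S\setminus0$ consists either of a pair over $R$ with a filtration of its generic fibre, or of two pairs over $R$ with the same generic fibre. Remove from $X_R$ the supports of the cokernels of these pairs, and the closures of the supports of the $\gr^i$ with $i\neq0$. The removed set is finite over $R$. On its complement, the family is pulled back from a single $R$-flat quotient of $\O$. The same is then true of its extension, so the cokernel over $0$ has finite support.

Given a pair over the fraction field, extend it to any $R$-flat pair $(F',s)$. Let $F\subset F'$ be the preimage of the largest subsheaf of $\coker(s)$ supported on the closure of the generic support of $\coker(s)$. Then $(F,s)$ is an extension which lies in $\fM_n$. This proves existence and properness.

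The subscheme $Z$ is determined by the pair outside any finite set, and the multiplicities of $\zeta$ are additive. So $(Z,\zeta)$ does not change when we pass to $\gr F$. By the Hilbert-Mumford criterion, each pair reaches the unique closed point of its fibre over $M_n$ through a filtration. Hence $(Z,\zeta)$ is constant on fibres. Conversely, refining $T_0(F)\subset T_0(F)+\O s\subset F$ degenerates any pair to $(\O_Z\oplus\bigoplus_i\O_{x_i},1)$, where $\zeta=\sum x_i$. This describes the points. The last morphism is then proper and quasi-finite.
\end{proof}

\begin{lemma}\label{lem:conn}
The morphism $\rho:\sI_n\to M_n$ is surjective with connected fibres.
\end{lemma}
\begin{proof}
The fibre over $(Z,\sum k_xx)$ is, as a set, the product of the punctual Quot schemes of length $k_x$ quotients of $I_Z$ at $x$. Each is non-empty. Each is the fixed locus of the connected unipotent group $(1+\mathfrak m_x)/(1+\mathfrak m_x^{k_x})$ on a Grassmannian of quotients of $I_Z/\mathfrak m_x^{k_x}I_Z$, so it is connected \cite[\S2]{Fog}.
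\end{proof}

\subsection{The obstruction theory}

For a family of pairs let $I=[\O_{\overline X}\to F]$, in degrees 0 and 1. As $F$ has codimension $\geq2$, the determinant of $I$ is canonically trivial. The following extends \cite[Thm.~2.7]{PT} and \cite[Thm.~3.19]{BKP1} to the unstable pairs in $\fM_n$.

\begin{proposition}\label{prop:etale}
The morphism $(F,s)\mapsto I$, from $\fM_n$ to the stack of perfect complexes on $\overline X$ with trivialized determinant, is \'etale.
\end{proposition}
\begin{proof}
Let $I_R$ be a deformation of $I$ over an Artin local ring $R$, with trivialized determinant. Outside a closed set $\Sigma$ of codimension $\geq3$, the complex $I$ is a sheaf of homological dimension $\leq1$. There $I_R$ locally has a resolution $\O^r\to\O^{r+1}$, and the maximal minors define a canonical map $I_R\to\det I_R=\O$. The local cohomology of $\O$ along $\Sigma$ lies in degrees $\geq3$, and $I_R$ lies in degrees $\leq1$. So the map extends uniquely over $\Sigma$.

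The local cohomology of $\O$ along the support of $F$ lies in degrees $\geq2$. Hence $\Ext^{<0}(I_R,\O)=0$, and a map $I_R\to\O$ is determined by its restriction to the complement of that support. Our map is thus the only one which agrees there with the trivialization. In particular it deforms $I\to\O$, so its cone is a flat deformation of $F$ with a section. By uniqueness, this construction is inverse to the given morphism on deformation groupoids.
\end{proof}

Put $\TT=R\pi_*R\sHom(I,I)_0[1]$. By Proposition \ref{prop:etale}, the derived stack of complexes with fixed determinant induces an obstruction theory $\TT^\vee\to\LL_{\fM_n}$, given by the Atiyah class \cite{STV}. The complex $R\sHom(I,I)_0$ is supported on the support of $F$. So the trace, the volume form and Serre duality make $\TT$ symmetric, as in \cite[\S2.2]{BKP2}. Consequently, a space $Y$ with a smooth morphism to $\fM_n$ has a symmetric obstruction theory with excess $T_{Y/\fM_n}$. On $\sI_n$ and $\sP_n$ it is the usual one.

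We now restrict to direct sums $(F'\oplus Q,(s,0))$ with $Q\in\fC_k$, for which $I=I'\oplus Q[-1]$. Put
\[\TT_Q=R\pi_*R\sHom(Q,Q)[1],\qquad K=R\pi_*R\sHom(I',Q).\]
The block diagonal part of $R\sHom(I,I)_0$ is identified with $R\sHom(I',I')_0\oplus R\sHom(Q,Q)$ by $(a,b)\mapsto(a+\tr(b)\,\mathrm{id}_{I'},b)$. The two summands are orthogonal. The pairing on the second is $\tr(b)\tr(b')-\tr(bb')$, which depends on $Q$ alone. We give $\TT_Q$ this form. Then
\begin{equation}\label{eq:split}
\TT=\TT'\oplus\TT_Q\oplus\Hyp(K)
\end{equation}
as symmetric complexes on $\fM_n\times\fC_k$. The Atiyah class of $I$ is trace-free, and it is the direct sum of those of $I'$ and $Q[-1]$. So the map $\phi$ on $\TT'\oplus\TT_Q$ is the sum of the maps given by these two Atiyah classes.

\subsection{Orientations}\label{sec:or}

The automorphism group of a pair is open in the affine space $1+\Hom(\coker(s),F)$, so it is connected. It therefore acts trivially on the orientation double cover of $\TT$. By \cite[Thm.~10.3]{Alp}, this cover descends to a double cover $\wt M_n\to M_n$.

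In the same way, the orientation cover of $\TT_Q$ descends to $\Sym^kX$. For $Q=\bigoplus\O_{x_i}$ with distinct $x_i$, we have $h^1(\TT_Q)=\bigoplus\Lambda^2T_{X,x_i}$, with a multiple of the wedge pairing. The maximal isotropic subspaces of $\Lambda^2\C^4$ form two families, and each is preserved by $\GL_4$. We declare one of them positive. The choice is specified in Section \ref{sec:formula}, and until then it does not matter. The product orientation is a section of the cover over the locus of distinct points. As $\Sym^kX$ is normal, it extends. Thus $\TT_Q$ is oriented on $\fC_k$.

By \eqref{eq:split}, an orientation of $\TT'$ now determines one of $\TT$. This defines the lift
\[\sigma:\wt M_n\times\Sym^kX\to\wt M_{n+k}.\]
These maps are associative. Indeed, as $X$ is connected, it is enough to check this when all the added points are distinct. Then there are no Ext groups between them, and both $\TT_Q$ and $K$ are direct sums over the points.

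For $\gamma=\beta=0$, the stack $\fM_k$ is the total space of the bundle $H^0(Q)$ over $\fC_k$, and $M_k=\Sym^kX$. On the point $M_0$ we have $\TT=0$. Applying $\sigma$ to its positive orientation, we obtain an orientation on each $\fM_k$, hence on $\Hilb^k(X)$. This is the orientation used to define $\sfH_k$. On the locus of distinct points it is the product of the orientations of $\Hilb^1(X)$.

\section{\texorpdfstring{$\DT$--$\PT_0$}{DT--PT0} correspondence}

In this section we prove \eqref{eq:fact}.

\subsection{Master spaces}

Fix $n_0$. Choose $m$ such that $F$ is $m$-regular for every pair in $\fM_n$ with $n\leq n_0$, and write $V_F=\pi_*(F(m))$. Let $n\leq n_0$, and let $N$ be the rank of the vector bundle $V_F$ on $\fM_n$. Its rank on $\fM_{n-k}$ is $N-k$.

\begin{definition}
Let $\varepsilon\in\{0,1\}$. Consider triples $(F,s,D)$, where $(F,s)\in\fM_n$ and $D\subset V_F\oplus\C^\varepsilon$ is a subspace of dimension $\ell$. A triple is \emph{stable} if
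\begin{enumerate}
\item[(a)] $D\cap V_{T_0(F)}=0$;
\item[(b)] the image of $D$ in $V_F$ generates $\coker(s)(m)$.
\end{enumerate}
The stack of stable triples is denoted by $G_{n,\ell}$ if $\varepsilon=0$, and by $Y_{n,\ell}$ if $\varepsilon=1$. We let $\C^*$ act on $Y_{n,\ell}$ by giving the summand $\C$ weight one.
\end{definition}

Note that
\[G_{n,0}=\sI_n,\qquad G_{n,N}=\sP_n,\qquad G_{n,N+1}=\varnothing.\]

\begin{proposition}\label{prop:proper}
The stacks $G_{n,\ell}$ and $Y_{n,\ell}$ are algebraic spaces, smooth over $\fM_n$ and proper over $M_n$. They have equivariant Jouanolou devices.
\end{proposition}
\begin{proof}
Let $g$ be an automorphism of a stable triple. Then $g-1$ kills $s$, so it factors as $F\to\coker(s)\to T_0(F)$. It maps $D$ into $D\cap V_{T_0(F)}=0$. By (b), $g=1$.

Let $\mathrm{Fr}$ be the frame bundle of $V_F$ over $\fM_n$. It is quasi-affine over a Quot scheme of $\O(-m)^{\oplus N}$, so it is quasi-projective with a linearized action of $\GL_N\times T$. The morphism $\mathrm{Fr}\to M_n$ is a good quotient, and in particular it is affine \cite{Alp}. On $\mathrm{Fr}\times\Gr(\ell,\C^N\oplus\C^\varepsilon)$ take the linearization $(\det D)^{-a}\otimes\det V_F$ with $a>N$. The GIT quotient is projective over $M_n$.

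We apply the relative Hilbert-Mumford criterion \cite{GHH}. One-parameter subgroups which have a limit in $\mathrm{Fr}$ correspond to filtrations. A triple is semistable if and only if, for every filtration,
\[\sum_{i\geq1}\Big(a\dim(D\cap V_{F^i})-\dim V_{F^i}\Big)+\sum_{i\leq0}\Big(\dim V_{F/F^i}-a\dim\im(D\to V_{F/F^i})\Big)\leq0.\]
If (a) and (b) hold, every term is $\leq0$. If (a) fails, the one-step filtration with $F^1=T_0(F)$ violates the inequality. If (b) fails, so does the one-step filtration in which $F^0$ is generated by $s$ and $D$. So the semistable locus is the locus of stable triples. It is open, and $\GL_N$ acts on it with trivial stabilizers. This proves the first statement.

The semistable locus has a Jouanolou device which is equivariant for $\GL_N\times T\times\C^*$ \cite[Prop.~2.20]{Hoy}. The group $\GL_N$ acts with trivial stabilizers on this affine scheme, so the quotient is again an affine scheme. It is the required device.
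\end{proof}

The covers $\wt G_{n,\ell}$ and $\wt Y_{n,\ell}$ therefore have virtual cycles. Their excess is
\[\sfR=\Hom\big(D,(V_F\oplus\C^\varepsilon)/D\big).\]
Let $\cJ_k$ be the space of sheaves $Q\in\fC_k$ together with a section which generates $Q(m)$. As a scheme it is $\Hilb^k(X)$.

\begin{lemma}\label{lem:fixed}
For $\ell\geq1$, the $\C^*$-fixed locus of $Y_{n,\ell}$ is
\[G_{n,\ell}\ \sqcup\ \bigsqcup_{k\geq0}G_{n-k,\ell-1}\times\cJ_k.\]
On the first piece, $\TT$ has no moving part and $\sfR^m=zD^\vee$. On the piece indexed by $k$, we have $F=F'\oplus zQ$ and $D=D'\oplus z\O$, and
\[\sfR^f=\Hom(D',V_{F'}/D')\oplus V_Q,\qquad\sfR^m=z\Hom(D',V_Q)\oplus z^{-1}(V_{F'}/D').\]
\end{lemma}
\begin{proof}
A fixed family is a family with gradings $F=\bigoplus F_i$ and $D=\bigoplus D_i$, where $s$ has degree 0 and the summand $\C$ has degree 1. For $i\neq0$ the sheaf $F_i$ is a summand of $\coker(s)$, so it has finite support. By (a), $D_i=0$ for $i\neq0,1$, and $D_1\to\C$ is injective on fibres. By (b), $D_i$ generates $F_i(m)$ for $i\neq0$. Hence $F_i=0$ for $i\neq0,1$.

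If $D_1=0$, then $F_1=0$. Otherwise $D_1$ is the graph of a section which generates $Q(m)$, where $Q=F_1$. In both cases, what remains of (a) and (b) is the stability of $(F_0,s,D_0)$. In the second case $(V_F\oplus z\C)/D=V_{F'}/D'\oplus zV_Q$, which gives the formulae for $\sfR$.
\end{proof}

The case $\gamma=\beta=0$, $\ell=1$, $n=k$ shows that $\TT_Q$ is a theory on $\cJ_k$ with excess $V_Q$. Let $[\cJ_k]^{\vir}$ be its virtual cycle. In general, the part of $\TT$ of positive weight on the $k$th piece is $zK$, by \eqref{eq:split}. We use $\sigma$ to identify the preimage of this piece in $\wt Y_{n,\ell}$ with $\wt G_{n-k,\ell-1}\times\cJ_k$. By the definition of $\sigma$, the fixed part $\TT'\oplus\TT_Q$ then has the product orientation. By Proposition \ref{prop:vir}, its virtual cycle is
\begin{equation}\label{eq:product}
[\wt G_{n-k,\ell-1}]^{\vir}\times[\cJ_k]^{\vir}.
\end{equation}

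The next lemma is all that we need to know about the interaction of the two factors.

\begin{lemma}\label{lem:c1}
We have $\rk K=k$, and $c_1(K)=c_1(\pi_*Q)$ as operators on Chow groups.
\end{lemma}
\begin{proof}
In $K$-theory, $K=\pi_*Q-R\pi_*(F'^\vee\otimes Q)$. Chow groups are spanned by proper push-forwards of fundamental classes of smooth quasi-projective varieties, so we may assume that the base is such a variety. The flat families $F'$ and $Q$ are supported in codimension $\geq2$ and $\geq4$. Hence $\ch(F'^\vee)\ch(Q)$ starts in degree $\geq6$. By Grothendieck-Riemann-Roch along $\overline X$, the Chern character of $R\pi_*(F'^\vee\otimes Q)$ starts in degree $\geq2$.
\end{proof}

\subsection{Rigidity}

For $Y=\wt G_{n,\ell}$ or $Y=\wt Y_{n,\ell}$ put
\[\nu(Y)=\sqrt{\td}(\TT)\,\td(\sfR)\,[yL_F^\vee]\cap[Y]^{\vir}.\]
Let $g_{n,\ell}=\rho_*\nu(\wt G_{n,\ell})\in\hA(\wt M_n)$. Then $g_{n,0}=\sfDT_n$, $g_{n,N}=\sfPT_n$ and $g_{n,N+1}=0$. On $\cJ_k$ put
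\[\nu_k=\sqrt{\td}(\TT_Q)\,\td(V_Q)\cap[\cJ_k]^{\vir},\qquad\delta_k=c_1(L_Q)-c_1(\pi_*Q),\]
and define
\[a_k^\pm=(-1)^k\rho_*\big((y^ke^{-\delta_k})^{\pm\frac12}\cap\nu_k\big)\in\hA(\Sym^kX).\]
We have $a_0^\pm=1$. These classes may depend on $m$, but they do not depend on $\gamma,\beta,n,\ell$.

\begin{proposition}\label{prop:step}
For $1\leq\ell\leq N+1$ and $j=N+1-\ell$, we have
\[g_{n,\ell}+\sfPT_{n-j}\star a^-_j=
\begin{cases}\sum_{k\geq0}\sfDT_{n-k}\star a_k^+&\text{if }\ell=1,\\ g_{n,\ell-1}&\text{if }\ell>1.\end{cases}\]
\end{proposition}
\begin{proof}
For a bundle $V$ with Chern roots $v$, put $\lambda(V)=\prod(1-e^{-v})$. Then $\td(V)/e(V)=1/\lambda(V)$, and $\sqrt{\td}(\Hyp(zK))/e(zK)=1/[zK]$. By Proposition \ref{prop:loc}, Lemma \ref{lem:fixed} and \eqref{eq:product}, the $\C^*$-equivariant class $\rho_*\nu(\wt Y_{n,\ell})$ is the push-forward to $\wt M_n$ of
\begin{equation}\label{eq:sum}
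\frac{\nu(\wt G_{n,\ell})}{\lambda(zD^\vee)}+\sum_{k\geq0}\frac{[yz^{-1}L_Q^\vee]}{[zK]}\cdot\frac{\nu(\wt G_{n-k,\ell-1})\times\nu_k}{\lambda\big(z\Hom(D',V_Q)\big)\,\lambda\big(z^{-1}(V_{F'}/D')\big)}.
\end{equation}

We claim that \eqref{eq:sum} is a polynomial in $\varpi=(1-z)^{-1}$, and we compute its values at $\varpi=0$ and $\varpi=1$. These correspond to $z=\infty$ and $z=0$. Recall that all Chern roots are nilpotent. For a bundle $V$ of positive rank, $1/\lambda(zV)$ is a polynomial in $\varpi$, with value 1 at $z=\infty$ and value 0 at $z=0$. For $1/\lambda(z^{-1}V)$ the two values are exchanged. Moreover,
\[\frac{[ze^x]}{[z]}=(1-\varpi)e^{\frac x2}+\varpi e^{-\frac x2},\qquad\frac{[yz^{-1}e^{-x}]}{[z]}=-(1-\varpi)y^{-\frac12}e^{\frac x2}-\varpi y^{\frac12}e^{-\frac x2}.\]
The first expression is 1 plus a nilpotent, so its inverse is also a polynomial. By Lemma \ref{lem:c1}, $K$ and $L_Q$ have the same rank $k$, and $c_1(L_Q)-c_1(K)=\delta_k$. Hence $[yz^{-1}L_Q^\vee]/[zK]$ is a polynomial in $\varpi$. Its value is $(-1)^k(y^ke^{-\delta_k})^{-1/2}$ at $z=\infty$, and $(-1)^k(y^ke^{-\delta_k})^{1/2}$ at $z=0$.

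At $z=\infty$, the first term of \eqref{eq:sum} contributes $g_{n,\ell}$. The $k$th summand survives only if $D'=V_{F'}$, that is, if $k=j$. In that case $G_{n-k,\ell-1}=\sP_{n-j}$. So the value at $z=\infty$ is the left-hand side of the proposition.

At $z=0$, the first term vanishes because $\ell\geq1$. The $k$th summand survives only if $(\ell-1)k=0$, and it then contributes $g_{n-k,\ell-1}\star a_k^+$. So the value at $z=0$ is the right-hand side.

Finally, $\wt Y_{n,\ell}$ is proper over $\wt M_n$, on which $\C^*$ acts trivially. So $\rho_*\nu(\wt Y_{n,\ell})$ is a power series in $u$. Since $\varpi=-u^{-1}+\cdots$, a polynomial in $\varpi$ which has no pole at $u=0$ is constant. The two values therefore agree.
\end{proof}

\begin{proof}[Proof of \eqref{eq:fact}]
Sum Proposition \ref{prop:step} over $\ell=1,\ldots,N+1$. The terms $g_{n,1},\ldots,g_{n,N}$ cancel, and $\fM_{n-j}$ is empty for $j>N$. We obtain
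\begin{equation}\label{eq:hall}
\sum_{k\geq0}\sfPT_{n-k}\star a_k^-=\sum_{k\geq0}\sfDT_{n-k}\star a_k^+\qquad(n\leq n_0).
\end{equation}
Write $\sfDT$, $\sfPT$, $\sfH$, $a^\pm$ for the generating series. For $\gamma=\beta=0$, the same $m$ works for all $n$, and the only $\PT_0$ pair has $F=0$. On the positive sheet of the double cover, \eqref{eq:hall} then reads $a^-=\sfH\star a^+$. In general \eqref{eq:hall} therefore gives
\[\sfDT\star a^+\equiv\sfPT\star\sfH\star a^+\pmod{q^{n_0+1}}.\]
The series $a^+$ is invertible and $n_0$ is arbitrary. This proves \eqref{eq:fact}.

Now let $X$ be projective and $T$ trivial. Let $\Xi\subset H^1(X,T_X)$ be a maximal non-degenerate subspace for the form $(\xi,\xi')\mapsto\int_X\iota_\xi\iota_{\xi'}\gamma\cup\omega$, where $\omega$ is the volume form. Fix an orientation of $\Xi$. Contraction with the Atiyah class of $I$ along $X$ gives a map $(\Xi\otimes\O)[-1]\to\TT$. It is an isometric embedding by the computation in \cite[\S4]{BKP1}, which applies to any family of perfect complexes. So Remark \ref{rem:red} defines reduced cycles on $\wt G_{n,\ell}$ and $\wt Y_{n,\ell}$, which extend those on $\wt\sI_n$ and $\wt\sP_n$.

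On a direct sum, the $\TT_Q$-component of the image of $\xi$ factors through $\mathrm{id}_Q\otimes\xi\in\Ext^1(Q,Q\otimes T_X)$. This class comes from $H^1(\sHom(Q,Q)\otimes T_X)$. Over an affine base this group vanishes, because the support of $Q$ is affine. So on a Jouanolou device the reduced fixed part of \eqref{eq:split} is $\TT'^{\red}\oplus\TT_Q$, and \eqref{eq:product} becomes $[\wt G_{n-k,\ell-1}]^\red\times[\cJ_k]^{\vir}$. Hence \eqref{eq:hall} holds for the reduced classes with the same $a^\pm$, and we conclude as before.
\end{proof}

\section{Hilbert schemes of points}

In this section we prove \eqref{eq:points}. Rational equivalence cannot be checked locally, so the reduction to $\C^4$ needs an argument.

\subsection{Universality}

By a \emph{family} we mean a smooth quasi-projective morphism $\cX\to S$ of relative dimension 4 to a smooth quasi-projective variety, together with a trivialization of $K_{\cX/S}$ and a line bundle $L$ on $\cX$. The fibres may be disconnected or empty. Fix $k$, and write $\cX^k$ for the fibre power over $S$.

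\begin{definition}
A \emph{natural class} of codimension $c$ assigns to every family an element of $A^c(\cX^k)$, subject to two conditions.
\begin{enumerate}
\item[(N1)] It commutes with base change along morphisms $S'\to S$.
\item[(N2)] For an \'etale morphism of families $\cX'\to\cX$ over $S$, it commutes with pull-back to the open subset of those $(x_1,\ldots,x_k)\in\cX'^k$ for which distinct $x_i$ have distinct images.
\end{enumerate}
\end{definition}

A partition $\alpha$ of $\{1,\ldots,k\}$ into $j$ blocks defines a partial diagonal $\Delta_\alpha:\cX^j\to\cX^k$. A \emph{tautological class} is an expression $\sum_\alpha\Delta_{\alpha*}P_\alpha$, where $P_\alpha$ is a polynomial in the classes $c_2,c_3,c_4$ of $T_{\cX/S}$ and the class $c_1(L)$ on the $j$ factors. Tautological classes are natural.

The \emph{standard family} is the disjoint union of $k$ copies of $\C^4$, where each copy has its own Calabi-Yau torus and its own character for $L$. We regard it as a family over an approximation of the classifying space which is accurate in codimension $\leq c$.

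\begin{proposition}\label{prop:univ}
A natural class which vanishes on the standard family vanishes on every family.
\end{proposition}
\begin{proof}
Let $\xi$ be a natural class. In the first three steps we show that, for any finite set of families, there is one tautological class which agrees with $\xi$ on all of them.

\medskip\noindent\textbf{Step 1: reduction to affine families.} Given $\cX\to S$, let $S'\to\cX^k$ be a Jouanolou device. The family $\cX_{S'}\to S'$ has $k$ sections. Their union $\Sigma$ is finite over $S'$, so it is affine. We construct an affine scheme $\cX'$ and an \'etale morphism $\cX'\to\cX_{S'}$ which is an isomorphism over $\Sigma$.

Let $U\to\cX_{S'}$ be a Jouanolou device, a torsor under a bundle $P$. Over the affine scheme $\Sigma$ it is trivial, so $U|_\Sigma\cong P|_\Sigma$ carries a tautological section of $P$. Extend this section to the affine scheme $U$. Its zero scheme meets $U|_\Sigma$ in a copy of $\Sigma$, and it is \'etale over $\cX_{S'}$ along that copy. We obtain $\cX'$ by inverting a function which is 1 on $\Sigma$ and 0 on the non-\'etale locus.

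The sections lift to a morphism $S'\to\cX'^k$, which lands in the open subset of (N2). Pull-back from $\cX^k$ to $S'$ is injective. So two natural classes which agree on $\cX'/S'$ agree on $\cX/S$. We may thus assume that $\cX$ and $S$ are affine.

\medskip\noindent\textbf{Step 2: a universal family.} For $r\gg0$, let $W_0$ be the smooth affine variety which parametrizes the following data:
\begin{itemize}
\item a decomposition $\C^r=\cT\oplus\cT'$ with $\dim\cT=4$;
\item a volume form on $\cT$;
\item a decomposition $\C^r=\mathcal L\oplus\mathcal L'$ with $\dim\mathcal L=1$.
\end{itemize}
Put $W=W_0\times\C^r$ and $E=T_{W_0}\oplus\cT'$, so that $T_W=E\oplus\cT$. For a finite-dimensional subspace $\Gamma\subset H^0(W,E)$, let $\cZ\subset W\times\Gamma$ be the set of $(w,e)$ such that $e$ vanishes transversally at $w$. Then $\cZ\to\Gamma$ is smooth of relative dimension 4. Its relative tangent bundle equals $\cT$ in $K$-theory, and $K_{\cZ/\Gamma}\cong\det\cT^\vee$ is trivialized. With the line bundle $\mathcal L$, it is a family.

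Let $\cX\to S$ be one of our affine families. Choose a closed embedding $\cX\subset\C^r\times S$ and splittings $\O^r=T_{\cX/S}\oplus\cT'=L\oplus\mathcal L'$. One value of $r$ serves for the whole finite set. We obtain a closed embedding $\cX\subset W\times S$. The composite $T_{\cX/S}\to T_W\to\cT$ is the identity, so $E|_\cX$ maps isomorphically to the normal bundle. As $W\times S$ is affine, the resulting surjection from $E^\vee$ to the conormal bundle lifts to a map from $E^\vee$ to the ideal of $\cX$. This is an element of $H^0(W,E)\otimes\O(S)$. By Nakayama's lemma, $\cX$ is open in its zero scheme. It vanishes transversally along $\cX$ and induces the given volume form.

For $\Gamma$ large, each of our families is therefore open in a base change of $\cZ\to\Gamma$.

\medskip\noindent\textbf{Step 3: the Chow groups of $\cZ^k$.} Enlarge $\Gamma$ so that $\Gamma\to\bigoplus_iE|_{w_i}$ is surjective for any set of at most $k$ distinct points $w_i$. Stratify $\cZ^k$ according to which points coincide. The stratum of a partition with $j$ blocks is open in a vector bundle over an open subset of $W^j$. So its Chow group is a quotient of $A^*(W^j)$.

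The variety $W$ is obtained from $\Gr(4,r)\times\PP^{r-1}$ by affine bundles and a $\C^*$-torsor. Hence $A^*(W^j)$ is generated by the Chern classes of $\cT$ and $\mathcal L$ on the factors, and $c_1(\cT)=0$. By excision, every class on $\cZ^k$ is tautological. In particular $\xi$ agrees with some $\sum_\alpha\Delta_{\alpha*}P_\alpha$ on $\cZ/\Gamma$. By (N1) and (N2), it does so on each of our families.

\medskip\noindent\textbf{Step 4: conclusion.} Apply the above to the set consisting of a given family and the standard family. We show that all $P_\alpha$ vanish, starting from the finest partition. Suppose this is known for the proper refinements of $\alpha$. Restrict to the component of the $k$th power of the standard family on which the points of the $i$th block $\alpha_i$ lie in the $i$th copy of $\C^4$. Only the diagonals of refinements of $\alpha$ meet this component. So
\[P_\alpha\cdot\prod_ic_4(T_i)^{|\alpha_i|-1}=0\]
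in the polynomial ring of equivariant parameters, where $T_i$ is the tangent bundle of the $i$th copy. The variables of $P_\alpha$ are algebraically independent in this ring. Hence $P_\alpha=0$.
\end{proof}

\subsection{Virtual cycles in families}

Let $\cX\to S$ be a family and let $H=\Hilb^k(\cX/S)$. The complex $R\sHom(I,I)_0$ is supported on the universal subscheme, which is finite over $H$. So $\TT$, its form, and the relative Atiyah class $\TT^\vee\to\LL_{H/S}$ are defined, and they depend only on an \'etale neighbourhood of the subscheme.

Near a finite subscheme of a fibre, there is an \'etale map $\cX\to\C^4\times S$ which is injective on that subscheme. It induces an \'etale map from a neighbourhood in $H$ to $\Hilb^k(\C^4)\times S$, compatible with $\TT$ and the Atiyah class. Hence $\TT$ is a relative obstruction theory. Moreover, the relative intrinsic normal cone is flat over $S$ and commutes with base change. A self-dual resolution as in \cite{OT} gives a cone $C\subset E_1$ which is flat over $S$. Lemma \ref{lem:iso}, applied to the fibres, shows that $C_\red$ is isotropic.

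The orientations of Section \ref{sec:or} on the fibres fit together. Indeed, the orientation cover is trivial on the connected fibres of the proper map $H\to\Sym^k(\cX/S)$. So it descends, in the classical topology, to this normal variety, and the product orientation extends from the locus of distinct points.

Thus $[H]^{\vir}=\sqrt{0_{E_1}^!}[C]$ is defined, and so is the class $\sfH_k$ on $\Sym^k(\cX/S)$. We identify classes on $\Sym^k(\cX/S)$ with symmetric classes on $\cX^k$, by push-forward.

\begin{lemma}\label{lem:natural}
Each homogeneous component of $\sfH_k$ is a natural class.
\end{lemma}
\begin{proof}
For $g:S'\to S$, flatness gives $g^![C]=[C\times_SS']$. The operator $g^!$ commutes with $\sqrt{0^!}$, with Chern classes and with proper push-forward. This is (N1). Over the locus in (N2), the map $\Sym^k(\cX'/S)\to\Sym^k(\cX/S)$ is \'etale. There the Hilbert scheme of $\cX'$, with its oriented obstruction theory and tautological bundle, is the base change of that of $\cX$, and likewise for the $k$th power. This is (N2).
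\end{proof}

For the family of mixed spaces over an approximation of $BT$, we recover the equivariant class $\sfH_k$ of the introduction.

\subsection{The closed formula}\label{sec:formula}

We use the Magnificent Four formula in the form recorded in \cite[\S6.2]{BKP2}. Let $t_1,\ldots,t_4$ be the characters of the coordinate functions of $\C^4$, with $t_1t_2t_3t_4=1$.

\begin{theorem}[Kool-Rennemo \cite{KR}]\label{thm:KR}
For suitable orientations of the schemes $\Hilb^k(\C^4)$,
\[\sum_k\Nek{\O}^{\DT}_{0,0,k}\,q^k=\Exp\Bigg(\frac{[t_1t_2][t_1t_3][t_2t_3]\,[y]}{[t_1][t_2][t_3][t_4]\,[y^{\frac12}q][y^{\frac12}q^{-1}]}\Bigg).\]
\end{theorem}

\begin{proof}[Proof of \eqref{eq:points}]
Let $\sfE_k$ be the coefficient of $q^k$ on the right-hand side of \eqref{eq:points}. It makes sense for families, with $\psi_r$ acting by $r^{j-4}$ in codimension $j$, and it is tautological. By Proposition \ref{prop:univ} and Lemma \ref{lem:natural}, it suffices to prove $\sfH_k=\sfE_k$ for the standard family. Both series are multiplicative for disjoint unions. So we may take $X=\C^4$ with its Calabi-Yau torus. A character $L$ can be absorbed into $y$, so let $L=\O$.

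We have
\[\frac{[t_1t_2][t_1t_3][t_2t_3]}{[t_1][t_2][t_3][t_4]}=\frac{\sum_i(t_i^{-1}-t_i)}{\prod_i(1-t_i)}=-\int_X\kappa_X,\qquad\frac{[y]}{[y^{\frac12}q][y^{\frac12}q^{-1}]}=-\sum_{j\geq1}[y^j]q^j.\]
Replacing $t_i$ by $t_i^r$ turns $\int_X\kappa_X$ into $\int_X\psi_r(\kappa_X)$. So the right-hand side of Theorem \ref{thm:KR} is $\sum_kq^k\int\sfE_k$. Equivariant integration is injective on $A^T_*((\C^4)^k)$, which is free of rank one over the polynomial ring. The scheme $\Hilb^k(\C^4)$ is connected, so it has only two orientations. Hence $\sfH_k=\epsilon_k\sfE_k$ with $\epsilon_k=\pm1$.

We now choose the positive family of isotropic subspaces in Section \ref{sec:or} so that $\epsilon_1=1$. For $k\geq2$, restrict to the locus of distinct points. There both $\sfH_k$ and $\sfE_k$ equal $\sfH_1^{\star k}/k!$. The equivariant Chow ring of this locus in $(\C^4)^k$ is the polynomial ring modulo $c_4(T_X)=s_1s_2s_3s_4$, where $s_i=c_1(t_i)$. The lowest term of $\sfH_1^{\star k}$ is a non-zero multiple of the $k$th power of
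\[c_3(T_X)=\pm(s_1+s_2)(s_1+s_3)(s_2+s_3).\]
This is not divisible by $s_1s_2s_3s_4$. So the common restriction is non-zero, and $\epsilon_k=1$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Invariants and insertions}

\subsection{Virtual cycles and numerical invariants}

\begin{proof}[Proof of Corollary \ref{cor:cycles}]
The part of $\sfDT_n$ of top dimension is $[y]^{\rk L_F}\rho_*[\wt\sI_n]^{\vir}$, and similarly for $\sfPT_n$. The class $\kappa_X$ has components of dimension $\leq1$, and its part of dimension 1 is $-c_3(X)$. So by \eqref{eq:points}, the part of $\sfH_k$ of top dimension $k$ is $(-[y]c_3(X))^{\star k}/k!$. Take the top-dimensional part of \eqref{eq:fact} and cancel the powers of $[y]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:num}]
By Proposition \ref{prop:proper} and Lemma \ref{lem:conn}, the map $\sI_n\to M_n$ is proper and surjective with connected fibres. So an orientation of $\sI_n$ descends to a section of $\wt M_n\to M_n$. The set $O_n$ of such sections is finite and non-empty.

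A section $o_{n+1}\in O_{n+1}$ determines a section $o_n\in O_n$ by the condition $\sigma(o_n,x)=o_{n+1}$. It does not depend on $x$, because $X$ is connected. An inverse limit of finite non-empty sets is non-empty. So there is a system of sections compatible with $\sigma$ for $k=1$, and hence for all $k$ by associativity. These sections orient $\sI_n$ and $\sP_n$. Restricting Theorem \ref{thm:main} to them gives an identity on the spaces $M_n$.

By Borel's fixed point theorem, $M_n^T$ is the image of $\sI_n^T$, so it is proper. Hence $\sP_n^T$ is proper. So is $(\Sym^kX)^T$, because $X^T$ is. By the localization theorem for algebraic spaces \cite{AKLPR}, equivariant integration is defined on $M_n$ and on $\Sym^kX$. It commutes with proper push-forward and turns $\star$ into the ordinary product.

The Riemann-Roch and localization theorems of Oh and Thomas \cite[Thms.~6.1, 7.1, 7.3]{OT} identify the integrals of $\sfDT_n$, $\sfPT_n$ and $\sfH_k$ with the Nekrasov genera, expanded at the identity of $T$. Under integration, $\psi_r$ becomes the substitution $t\mapsto t^r$ on characters of $T$. Writing $k=rj$ in \eqref{eq:points} therefore gives the stated plethystic exponential.

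For $X$ projective and $T$ trivial, the exponent is
\[\frac12\int_Xc_1(L)c_3(X)\cdot\sum_{j\geq1}j\,(y^{\frac j2}+y^{-\frac j2})\,q^j,\]
and $\Exp(\sum_jjx^j)=M(x)$. The reduced case is the same.
\end{proof}

\subsection{Multiplicative insertions}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Multiplying $g$ by a constant multiplies the coefficient of $q^n$ on both sides of \eqref{eq:fact} by the same factor. So we may assume $g(0)=1$.

Suppose $f''=\lambda f$ and $g''=\lambda g$. Then each homogeneous component of \eqref{eq:fact} is a polynomial identity in $\lambda$ and $\mu=g'(0)$. By Theorem \ref{thm:main} it holds for $\lambda=\frac14$ and $\mu=-\frac{y+1}{2(y-1)}$, hence for $\lambda=\frac14$ and all $\mu$. Multiplying all Chern roots by $\epsilon$ replaces $(\lambda,\mu)$ by $(\epsilon^2\lambda,\epsilon\mu)$, and it multiplies a given component on both sides by the same power of $\epsilon$. So the identity holds for a Zariski dense set of $(\lambda,\mu)$, hence for all of them.

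For the converse, take $X=\mathrm{Tot}(\O_{\PP^2}(-1)\oplus\O_{\PP^2}(-2))$ with its 3-dimensional Calabi-Yau torus, and $L=\O_X$. Let $S$ be the zero section, and take $\gamma,\beta$ from $\ch(\O_S)$. The only proper subscheme of this class without embedded or isolated points is $S$. Hence $\sI_1=\sP_1=\{S\}$. At this point $\TT=R\Gamma(N_{S/X})=0$ in $K$-theory. The space $\sP_2$ is empty, because $S$ is Cohen-Macaulay \cite[\S2.1]{BKP2}. The points of $M_2$ are the pairs $(S,x)$ with $x\in X$. So \eqref{eq:fact} says that $\sfDT_2=\sfPT_1\star\sfH_1$.

We localize this identity at $(S,p)$, for a fixed point $p\in X$. Choose toric coordinates at $p$ with $S=\{x_3=x_4=0\}$, and put $a=c_1(t_3)$ and $b=c_1(t_4)$. These are independent variables. There are two fixed points of $\sI_2$ over $(S,p)$, and they are reduced \cite[\S5.3]{BKP2}. They are obtained by adding to $\O_S$ a monomial of weight $w=t_3$ or $w=t_4$. At such a point $L_F=1+w$, and
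\[\TT=\TT_{\O_p}+K+K^\vee,\qquad K=R\Hom(I_S,w\O_p)=w\,(t_3^{-1}+t_4^{-1}-t_3^{-1}t_4^{-1})\]
in $K$-theory. At the point $p$ of $\Hilb^1(X)$ the same formula holds with $K=1$. The contribution of this last point is
\[\pm\frac{f(s_1+s_2)f(s_1+s_3)f(s_2+s_3)}{f(s_1)f(s_2)f(s_3)f(s_4)},\]
which is non-zero. Dividing by it, we obtain from the localization formula
\[\pm\,\frac{g(a)f(b)}{f(b-a)}\pm\frac{g(b)f(a)}{f(a-b)}=1.\]
The terms of lowest order force both signs to be $+$. Thus
\[g(a)f(b)-g(b)f(a)=f(b-a).\]
Differentiating twice in $a$ at $a=0$ gives $f''=\lambda f$ with $\lambda=g''(0)$. Differentiating once gives $g=f'+g'(0)f$, so $g''=\lambda g$ as well.
\end{proof}

\begin{thebibliography}{AKLPR}

\bibitem[Alp]{Alp} J.~Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier 63 (2013).

\bibitem[AHH]{AHH} J.~Alper, D.~Halpern-Leistner, J.~Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).

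\bibitem[AKLPR]{AKLPR} D.~Aranha, A.~Khan, A.~Latyntsev, H.~Park, C.~Ravi, \emph{The stacky concentration theorem}, preprint (2024).

\bibitem[BKP1]{BKP1} Y.~Bae, M.~Kool, H.~Park, \emph{Counting surfaces on Calabi-Yau 4-folds I: foundations}, arXiv:2208.09474.

\bibitem[BKP2]{BKP2} Y.~Bae, M.~Kool, H.~Park, \emph{Counting surfaces on Calabi-Yau 4-folds II: $\DT$--$\PT_0$ correspondence}, arXiv:2402.06526.

\bibitem[BF]{BF} K.~Behrend, B.~Fantechi, \emph{The intrinsic normal cone}, Invent. Math. 128 (1997).

\bibitem[Boj]{Boj} A.~Bojko, \emph{Wall-crossing for zero-dimensional sheaves and Hilbert schemes of points on Calabi-Yau 4-folds}, arXiv:2102.01056.

\bibitem[BKLT]{BKLT} A.~Bojko, N.~Kuhn, H.~Liu, F.~Thimm, \emph{Wall-crossing for equivariant DT4 invariants}, arXiv:2608.23515.

\bibitem[Bri]{Bri} T.~Bridgeland, \emph{Hall algebras and curve-counting invariants}, J. Amer. Math. Soc. 24 (2011).

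\bibitem[CKM]{CKM} Y.~Cao, M.~Kool, S.~Monavari, \emph{$K$-theoretic DT/PT correspondence for toric Calabi-Yau 4-folds}, arXiv:1906.07856.

\bibitem[EG]{EG} D.~Edidin, W.~Graham, \emph{Equivariant intersection theory}, Invent. Math. 131 (1998).

\bibitem[Fog]{Fog} J.~Fogarty, \emph{Algebraic families on an algebraic surface}, Amer. J. Math. 90 (1968).

\bibitem[FLV]{FLV} L.~Fu, R.~Laterveer, C.~Vial, \emph{The generalized Franchetta conjecture for some hyper-K\"ahler varieties}, J. Math. Pures Appl. 130 (2019).

\bibitem[GP]{GP} T.~Graber, R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).

\bibitem[GHH]{GHH} M.~Gulbrandsen, L.~Halle, K.~Hulek, \emph{A relative Hilbert-Mumford criterion}, Manuscripta Math. 148 (2015).

\bibitem[Hoy]{Hoy} M.~Hoyois, \emph{The six operations in equivariant motivic homotopy theory}, Adv. Math. 305 (2017).

\bibitem[JU]{JU} D.~Joyce, M.~Upmeier, \emph{Bordism categories and orientations of moduli spaces}, arXiv:2503.20456.

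\bibitem[Kar]{Kar} I.~Karpov, \emph{GW/PT-correspondence for CY 4-folds-I: Canonical Orientations}, arXiv:2610.02061.

\bibitem[KL]{KL} Y.-H.~Kiem, J.~Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. 26 (2013).

\bibitem[KP]{KP} Y.-H.~Kiem, H.~Park, \emph{Localizing virtual cycles for Donaldson-Thomas invariants of Calabi-Yau 4-folds}, arXiv:2012.13167.

\bibitem[KR]{KR} M.~Kool, J.~V.~Rennemo, \emph{Proof of a magnificent conjecture}, arXiv:2507.02852.

\bibitem[KLT]{KLT} N.~Kuhn, H.~Liu, F.~Thimm, \emph{The 3-fold $K$-theoretic DT/PT vertex correspondence holds}, arXiv:2311.15697.

\bibitem[Loc]{Loc} \emph{$K$-theoretic zero-dimensional Donaldson-Thomas invariants for local Calabi-Yau 4-folds}, arXiv:2612.38950.

\bibitem[Moc]{Moc} T.~Mochizuki, \emph{Donaldson type invariants for algebraic surfaces}, Lecture Notes in Math. 1972, Springer (2009).

\bibitem[NY]{NY} H.~Nakajima, K.~Yoshioka, \emph{Perverse coherent sheaves on blowup, III: Blow-up formula via wall-crossing}, Kyoto J. Math. 51 (2011).

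\bibitem[Nek]{Nek} N.~Nekrasov, \emph{Magnificent four}, arXiv:1712.08128.

\bibitem[OT]{OT} J.~Oh, R.~P.~Thomas, \emph{Counting sheaves on Calabi-Yau 4-folds, I}, Duke Math. J. 172 (2023).

\bibitem[Oko]{Oko} A.~Okounkov, \emph{Lectures on $K$-theoretic computations in enumerative geometry}, arXiv:1512.07363.

\bibitem[PT]{PT} R.~Pandharipande, R.~P.~Thomas, \emph{Curve counting via stable pairs in the derived category}, Invent. Math. 178 (2009).

\bibitem[Par]{Par} H.~Park, \emph{Virtual pullbacks in Donaldson-Thomas theory of Calabi-Yau 4-folds}, arXiv:2110.03631.

\bibitem[STV]{STV} T.~Sch\"urg, B.~To\"en, G.~Vezzosi, \emph{Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes}, J. Reine Angew. Math. 702 (2015).

\end{thebibliography}
\end{document}
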